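\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,a4wide,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\SL}{\mathrm{SL}}
\newcommand{\res}{\mathrm{res}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\hh}{\hat{h}}
\def\BC{\mathbb{C}}
\def\BQ{\mathbb{Q}}
\def\BZ{\mathbb{Z}}
\def\Qbar{\overline{\mathbb{Q}}}

\begin{document}

\title{The N\'eron--Tate height of algebraic points on the modular curves $X_1(N)$ and $X(N)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent\textbf{Abstract.}
We express the N\'eron--Tate height of every algebraic point of $X_1(N)$ and $X(N)$ in terms of Faltings heights, with an additive error $O(\log\log N)$ and a relative error $O(N^{-1/2})$. For large $N$, this proves the Bogomolov conjecture for these curves with an exceptional set that consists exactly of the cusps. All other points have height at least $(\frac12-o(1))\log N$ on $X_1(N)$, and at least $(1-o(1))\log N$ on $X(N)$. Both constants are best possible.

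{\flushleft
\textbf{Keywords:} Modular curves, N\'eron--Tate height, Faltings height, Bogomolov conjecture.\\
\textbf{Mathematics Subject Classification:} 11G18, 11G50, 14G40.}

\section{Introduction}

If $D$ is a divisor of degree zero on a smooth projective curve over $\Qbar$, we write $\hh(D)=\langle D,D\rangle$ for its absolute \emph{N\'eron--Tate height}, taken with respect to twice the theta divisor of the Jacobian.

Let $X$ be a modular curve of level $N$ and genus at least $2$, and let $\infty$ be one of its cusps. By the Manin--Drinfeld theorem, the function $P\mapsto\hh(P-\infty)$ vanishes at all the cusps and is independent of the choice of $\infty$. The Bogomolov conjecture, proved by Ullmo \cite{Ull}, says that this function exceeds a positive constant outside a finite subset of $X(\Qbar)$. To make the statement explicit, one has to find both the constant and the finite set.

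The constant has received much attention. Building on Zhang \cite{Zha} and on Abbes and Ullmo \cite{AU}, Michel and Ullmo \cite{MU} showed that for $\epsilon>0$ and large squarefree $N$ prime to $6$, the set
\begin{equation}\label{eq:MU}
\Big\{P\in X_0(N)(\Qbar)\;:\;\hh(P-\infty)\le\big(\tfrac23-\epsilon\big)\log N\Big\}
\end{equation}
is finite. Mayer \cite{May} proved the same for $X_1(N)$, with $\frac34$ in place of $\frac23$, when $N$ is large, odd, squarefree and has two coprime factors $\ge4$. Related results are in \cite{BC} for $X_0(p^2)$, in \cite{GvP} for $X(N)$, and in the recent preprint \cite{Ara}. These works rest on the self-intersection of the dualizing sheaf. That invariant does not say which points belong to a set like (\ref{eq:MU}), or how small their heights can be.

Less is known about individual points. The points of height zero on $X_0(p)$ were determined by Baker \cite{Bak} and Tamagawa \cite{Tam}, as conjectured by Coleman, Kaskel and Ribet \cite{CKR}. The height of a Heegner point of fixed discriminant on $X_0(N)$ is known asymptotically \cite{MU,Paz}. Parent \cite{Par} compared $\hh$ with the $j$-height on $X_0(p)$, on the way to height bounds that are polynomial in $p$. We know of no earlier estimate that holds at all points and has an error of smaller order than $\log N$.

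We prove such an estimate for $X_1(N)$ and $X(N)$, with no condition on the factorization of $N$. A non-cuspidal point of $X_1(N)$ is a pair $(E,T)$, where $E$ is an elliptic curve and $T\in E$ has order $N$. A non-cuspidal point of $X(N)$ is a triple $(E,T_1,T_2)$, where $T_1,T_2$ is a basis of $E[N]$ with a prescribed Weil pairing. Let $h_F$ be the stable Faltings height. Its additive normalization does not matter here, and we fix one for which $h_F\ge0$. Put
\[
H(P):=\begin{cases}
h_F(E)+h_F(E/\langle T\rangle)+\frac12\log N&\text{if } P=(E,T)\in X_1(N),\\
2h_F(E)+\log N&\text{if } P=(E,T_1,T_2)\in X(N),\\
0&\text{if $P$ is a cusp.}
\end{cases}
\]

\begin{thm}\label{Main}
There is an effectively computable absolute constant $C$ with the following property. Let $N\ge5$, and let $X$ be $X_1(N)$ or $X(N)$. Every $P\in X(\Qbar)$ satisfies
\begin{equation}\label{eq:main1}
\big|\hh(P-\infty)-H(P)\big|\le C\Big(\log\log N+\frac{H(P)}{\sqrt N}\Big),
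\end{equation}
and any two distinct points $P,Q\in X(\Qbar)$ satisfy
\begin{equation}\label{eq:main2}
\hh(P-Q)\ge\Big(1-\frac{C}{\sqrt N}\Big)\big(H(P)+H(Q)\big)-C\log\log N.
\end{equation}
\end{thm}

Nothing here depends on the degrees of $P$ and $Q$. Write $m(X)$ for the infimum of $\hh(P-\infty)$ over all non-cuspidal $P\in X(\Qbar)$.

\begin{corollary}\label{cor}
For $N\ge5$ we have
\begin{equation}\label{eq:gap}
m(X_1(N))\ge\tfrac12\log N-O(\log\log N)\quad\text{and}\quad m(X(N))=\log N+O(\log\log N).
\end{equation}
If all prime factors of $N$ are $1$ modulo $4$, then $m(X_1(N))=\frac12\log N+O(\log\log N)$. The essential minimum of $\hh(P-\infty)$ on $X(N)$ is $\log N+O(\log\log N)$.
\end{corollary}

The proof does not use the self-intersection of the dualizing sheaf, or any description of the stable models. We write $-\hh(P-Q)$ as a sum, over all places, of the electrical resistance between $P$ and $Q$, following Gross \cite{Gro}, Chinburg and Rumely \cite{CR} and Zhang \cite{Zha}. At the infinite places the resistance is controlled by the spectral gap, as in the bounds for Green functions of Jorgenson and Kramer \cite{JK} and Bruin \cite{Bru}. The main work is at the primes dividing $N$. There we estimate the radius of the largest disc around $P$ from the differential equation satisfied by torsion points, and we find that it matches the local term in Faltings' isogeny formula. The shape of $H$ on $X_1(N)$ is reminiscent of the Kodaira--Spencer isomorphism at Iwahori level \cite{Dia}.

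We end this introduction with a few words on sharpness. By Corollary \ref{cor}, neither leading constant in (\ref{eq:gap}) can be increased. In particular, Mayer's finite set can contain non-cuspidal points. Up to the error in (\ref{eq:main1}), they are the pairs $(E,T)$ with $h_F(E)+h_F(E/\langle T\rangle)\le(\frac14-\epsilon)\log N$. Some relative error in (\ref{eq:main1}) is unavoidable: for a fixed curve of genus $g$ and degree $\mu$ over the $j$-line, the quotient $\hh(P-\infty)/H(P)$ tends to $12g/\mu<1$ as $H(P)\to\infty$. Finally, (\ref{eq:main2}) shows that for large $N$ the difference of two distinct points is torsion only if both are cusps.

\section{Preliminary results}

From now on $N\ge5$, the curve $X$ is $X_1(N)$ or $X(N)$, and $Y\subset X$ is the complement of the cusps. All implied constants are absolute and effective. We work over a number field $K$ over which the points under consideration are defined and the associated elliptic curves are semistable. For a place $v$ of $K$, let $|\cdot|=|\cdot|_v$ extend the usual absolute value of $\BQ$, let $\BC_v$ be the completed algebraic closure of $K_v$, and set $n_v=[K_v:\BQ_v]/[K:\BQ]$. Define
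\[
\varepsilon_v=\begin{cases}1&\text{if $v$ is infinite,}\\ (\log p)/p&\text{if $v$ lies above a prime $p\mid N$,}\\ 0&\text{otherwise.}\end{cases}
\]
Splitting the primes at $\log N$, we get
\begin{equation}\label{eq:eps}
\sum_v n_v\varepsilon_v=1+\sum_{p\mid N}\frac{\log p}{p}\ll\log\log N.
\end{equation}

\medskip
We begin with Faltings heights. Let $\omega\ne0$ be an invariant differential on $E/K$. At a finite place, $\|\omega\|_v$ is the norm for which a N\'eron differential has norm $1$. At an infinite place, $\|\omega\|_v^2$ is a fixed multiple of $\int_{E(\BC)}|\omega\wedge\bar\omega|$. Then $h_F(E)=-\sum_v n_v\log\|\omega\|_v$. By \cite[Proposition 2.1]{Sil}, it is comparable with the Weil height of $j(E)$:
\begin{equation}\label{eq:jF}
1+h_F(E)\ll 1+h(j(E))\ll 1+h_F(E).
\end{equation}

For $T\in E$ of order $N$, let $\hat\varphi_T:E/\langle T\rangle\to E$ be the dual of the quotient map $\varphi_T$. At a finite place put
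\[
\delta_v(T)=\log\|\omega\|_v-\log\|\hat\varphi_T^*\omega\|_v,\qquad\text{so that}\qquad 0\le\delta_v(T)\le-\log|N|_v.
\]
Faltings' isogeny formula \cite[Lemma 5]{Fal} for $\hat\varphi_T$ reads
\[
\sum_{v\nmid\infty}n_v\delta_v(T)=h_F(E/\langle T\rangle)-h_F(E)+\tfrac12\log N.
\]
For $P\in Y(K)$ and $v$ finite, set $\delta_v(P)=\delta_v(T)$ if $X=X_1(N)$, and $\delta_v(P)=-\log|N|_v$ if $X=X(N)$. Set $\delta_v(P)=0$ if $v$ is infinite. We define
\[
H_v(P)=\delta_v(P)-2\log\|\omega\|_v,
\]
and $H_v(P)=0$ if $P$ is a cusp. In all cases
\begin{equation}\label{eq:Hsum}
\sum_v n_vH_v(P)=H(P).
\end{equation}

\begin{lemma}\label{lem:hecke}
If $v$ is finite and $E$ has good reduction at $v$, then $\max_T\delta_v(T)=-\log|N|_v+O(\varepsilon_v)$, where $T$ runs over the points of order $N$.
\end{lemma}

\begin{proof}
The lattices containing $\BZ+\tau\BZ$ with cyclic quotient of order $N$ are the
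$\frac1a\big(\BZ+\frac{a\tau+b}{d}\BZ\big)$ with $ad=N$, $a\ge1$, $0\le b<d$ and $\gcd(a,b,d)=1$. Let $\psi(N)$ be their number. We use two identities of Autissier \cite[Lemmes 2.2 and 2.3]{Aut}, which are also stated in \cite[Section 2]{BP}:
\[
\prod_{a,b,d}\Delta\Big(\frac{a\tau+b}{d}\Big)=\pm\Delta(\tau)^{\psi(N)},\qquad
\sum_{a,b,d}\log a=\psi(N)\sum_{p^n\|N}\frac{p^n-1}{p^{n-1}(p^2-1)}\log p.
\]
For a cyclic subgroup $G\subset E$ of order $N$, let $\omega_G$ be the differential on $E/G$ that pulls back to $\omega$. The first identity says that
$\prod_G\Delta(E/G,\omega_G)=\pm\big(\prod a\big)^{12}\Delta(E,\omega)^{\psi(N)}$.
If $\|\omega\|_v=1$, then $|\Delta(E,\omega)|=1$, and for $G=\langle T\rangle$ we have
$\log|\Delta(E/G,\omega_G)|=12(\log|N|+\delta_v(T))$.
So the mean of $\log|N|+\delta_v(T)$ equals the mean of $\log|a|_v$, which is $O(\varepsilon_v)$ by the second identity. Since $\delta_v(T)\le-\log|N|$ for all $T$, the lemma follows.
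\end{proof}

\medskip
We turn to the cusps. All cusps are regular, since $N\ge5$. At a cusp $c$ of width $w$, the Tate curve gives a formal parameter $s_c$ with $s_c^w=q$. On $X(N)$ we have $w=N$. On $X_1(N)$ the group $\langle T\rangle$ meets $\mu_N$ in $\mu_{N/w}$. Hence $\varphi_T$ is induced by $u\mapsto u^{N/w}$, its dual is induced by $u\mapsto u^w$, and the Tate parameter of $E/\langle T\rangle$ is $s_c^{N/w}$ times a root of unity.

At an infinite place, the regions $\{|s_c|<e^{-2\pi}\}$ are disjoint embedded discs in $X(\BC)$. At a finite place, let $X^{\an}$ be the Berkovich curve over $\BC_v$. The set $\{|j|>1\}\subset X^{\an}$ is the disjoint union of the \emph{cuspidal discs} $\{|s_c|<1\}$, and its complement is therefore connected. We call a point of $X^{\an}$ an \emph{ordinary vertex} if it lies over the Gauss point of the $j$-line. The boundary point of a cuspidal disc is an ordinary vertex.

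For $P\in Y(K)$, put $\kappa_v(P)=-\log|s_c(P)|$ if, for some cusp $c$, either $v$ is finite and $|s_c(P)|<1$, or $v$ is infinite and $|s_c(P)|<e^{-4\pi}$. Put $\kappa_v(P)=0$ in all other cases, and also when $P$ is a cusp. On $X_1(N)$, the inequality $w+N/w\ge2\sqrt N$ gives
\[
2\sqrt N\,\kappa_v(P)\le\log^+|j(E)|+\log^+|j(E/\langle T\rangle)|+O(1),
\]
with no error term at finite places. On $X(N)$ we get $N\kappa_v(P)\le\log^+|j(E)|+O(1)$ in the same way. By (\ref{eq:jF}), it follows that
\begin{equation}\label{eq:kappa}
\sum_v n_v\kappa_v(P)\ll\frac{H(P)}{\sqrt N}.
\end{equation}

We attach a non-zero cotangent vector $\xi_P$ to each point $P\in X(K)$. At a cusp it is $ds_c$. At a point of $Y$ it is the image of $\omega^{\otimes2}$ under the Kodaira--Spencer isomorphism, which sends $(du/u)^{\otimes 2}$ to $dq/q$ on the Tate curve.

\medskip
Next we recall the local decomposition of $\hh$, see \cite{Gro}. To a divisor $D$ of degree zero and a place $v$ one attaches a N\'eron function $g_{D,v}$, defined up to a constant. It is additive in $D$ and equals $-\log|f|$ when $D=\mathrm{div}(f)$. If $D$ and $D'$ have disjoint supports, then $\sum_v n_vg_{D',v}(D)=-\langle D,D'\rangle$.

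Let $P\ne Q$, and let $s_P,s_Q$ be local parameters with differentials $\xi_P,\xi_Q$. Define
\[
R_v(P,Q)=\lim_{z\to P}\big(g_{P-Q,v}(z)+\log|s_P(z)|\big)-\lim_{z\to Q}\big(g_{P-Q,v}(z)-\log|s_Q(z)|\big).
\]
Choose $f\in K(X)$ with a simple zero at $P$ and a simple pole at $Q$, and put $D'=P-Q-\mathrm{div}(f)$. Then $g_{D',v}(P-Q)=R_v(P,Q)+\log|\alpha|_v$, where $\alpha\in K^\times$ does not depend on $v$. The product formula gives
\begin{equation}\label{eq:decomp}
\hh(P-Q)=-\sum_v n_vR_v(P,Q).
\end{equation}

At an infinite place, $g_{P-Q,v}$ is harmonic outside $P$ and $Q$. Suppose now that $v$ is finite. We measure lengths on $X^{\an}$ so that the skeleton of an annulus $\{r<|t|<r'\}$ has length $\log(r'/r)$. For points $o,o'$ of type~2, let $\res(o,o')$ be the effective resistance between them in any skeleton that contains them. This is a distance function, and it is at most the length of any path from $o$ to $o'$. The function $g_{P-Q,v}$ is the potential of a unit current from $P$ to $Q$ \cite{CR,Zha}. Thus, if $P_r$ denotes the boundary point of the disc $\{|s_P|\le r\}$ around $P$, then for all small $r\in|\BC_v^\times|$
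\[
R_v(P,Q)=\res(P_r,Q_r)+2\log r.
\]
We also put $R_v(P,o)=\res(P_r,o)+\log r$, which is independent of small $r$. The triangle inequality gives
\begin{equation}\label{eq:triangle}
R_v(P,Q)\le R_v(P,o)+R_v(Q,o)\quad\text{and}\quad|R_v(P,o)-R_v(P,o')|\le\res(o,o').
\end{equation}

\begin{lemma}\label{lem:paths}
Let $v$ be finite and let $f$ be a non-constant rational function on $X$.
\begin{enumerate}
\item[(a)] A path along which $\log|f|$ is strictly monotone has length at most the variation of $\log|f|$ along it. It extends to such a path joining a zero of $f$ to a pole of $f$.
\item[(b)] Suppose that $f$ is regular on $Y$, that $|j(P)|\le1$ and that $df(P)\ne0$. Then there is an ordinary vertex $o$ with
\[
R_v(P,o)\le\log|f-f(P)|(o)-\log|df(P)/\xi_P|.
\]
\item[(c)] Let $\iota:\{|t|<r_1\}\to X^{\an}$ be an open immersion with $\iota(0)=P$ and $\iota^*\xi_P=dt$. If $o$ is not in its image, then $R_v(P,o)\ge\log r_1$, with equality when $o$ is the boundary point of the image.
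\end{enumerate}
\end{lemma}

\begin{proof}
By the slope formula \cite[Theorem 5.15]{BPR}, the function $\log|f|$ is locally constant outside a finite graph, and piecewise linear with integer slopes on that graph. Moreover its outgoing slopes add up to zero at every point other than a zero or a pole. A non-zero integer slope is at least $1$ in absolute value, and a strictly monotone path can be prolonged until it meets a zero or a pole. This proves (a).

For (b), apply (a) to $f-f(P)$. We obtain a path from $P_r$ to a cusp, along which $|f-f(P)|$ strictly increases from the value $r|df(P)/\xi_P|$. It enters a cuspidal disc through an ordinary vertex $o$, and its length up to $o$ bounds $\res(P_r,o)$.

In (c), the whole current from $P_r$ to $o$ passes through the segment joining $P_r$ to the boundary of the disc. This segment has length $\log(r_1/r)$.
\end{proof}

\medskip
The last ingredient is a differential equation. Write a pair $(E,\omega)$ in the form
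\[
\mathbf y^2=4\mathbf x^3-g_2\mathbf x-g_3,\qquad\omega=d\mathbf x/\mathbf y,\qquad\Delta=g_2^3-27g_3^2.
\]
Let $T=(x,y)$ be a point of order $N$, and let $f_T$ be a function on $E$ with divisor $N(T)-N(O)$. Comparing residues, we can define a scalar $A=A(T)$ by
\begin{equation}\label{eq:eta}
\eta_T:=\frac1N\frac{df_T}{f_T}=\Big(\frac12\cdot\frac{\mathbf y+y}{\mathbf x-x}-A\Big)\omega.
\end{equation}
Let $S\to Y$ be the $\mathbb G_m$-torsor of the choices of $\omega$. Its coordinate ring is the ring of weakly holomorphic modular forms on $X$. It is generated by $g_2$, $g_3$, $\Delta^{-1}$ and the coordinates $x,y$ of the one or two marked points. The forms $A,x,y$ have weights $1,2,3$. On this ring we have the Serre derivation $\partial=q\frac{d}{dq}-\frac{k}{12}E_2$, where $k$ is the weight. If $f$ has weight zero, then
\begin{equation}\label{eq:KS}
df(P)=\partial f(P,\omega)\,\xi_P.
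\end{equation}
The following formulas are classical, see \cite{FS}.

\begin{lemma}\label{lem:ode}
We have $\partial g_2=6g_3$, $\partial g_3=\frac13g_2^2$, $\partial\Delta=0$, and
\[
\partial A=-Ax-\tfrac12y,\qquad\partial x=Ay+2x^2-\tfrac13g_2,\qquad\partial y=3xy+A\big(6x^2-\tfrac12g_2\big).
\]
\end{lemma}

\begin{proof}
Take $E=\BC/2\pi i(\BZ+\tau\BZ)$ and $\omega=dz$. Then $g_2=E_4/12$ and $g_3=-E_6/216$, so the first three formulas are Ramanujan's. Let
$\theta=\sum_{n\in\frac12+\BZ}(-1)^{n-1/2}q^{n^2/2}e^{nz}$ and $L=\theta'/\theta$, where a prime denotes $d/dz$. At the point $T$ given by $z=2\pi i(\alpha\tau+\beta)$ we have
\[
A=L+\alpha,\qquad x=\tfrac1{12}E_2-L',\qquad y=-L'',\qquad 6x^2-\tfrac12g_2=-L'''.
\]
By the heat equation $q\,\partial\theta/\partial q=\frac12\theta''$, the derivatives with $\alpha,\beta$ fixed are
\[
q\frac{dL}{dq}=\tfrac12L''+AL',\qquad q\frac{dL'}{dq}=\tfrac12L'''+L'^2+AL''.
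\]
Together with $q\,dE_2/dq=(E_2^2-E_4)/12$, these give $\partial A$ and $\partial x$. Differentiating $y^2=4x^3-g_2x-g_3$ gives $\partial y$.
\end{proof}

\section{Proof of Theorem \ref{Main}}

In view of (\ref{eq:Hsum}) and (\ref{eq:decomp}), we must compare $R_v$ with $-H_v$ at every place. We start at the finite places, where we first show that the choice of an ordinary vertex hardly matters.

\begin{lemma}\label{lem:diam}
If $v$ is finite, any two ordinary vertices satisfy $\res(o,o')=O(\varepsilon_v)$.
\end{lemma}

\begin{proof}
Let $p$ be the residue characteristic. If $p\nmid N$, then $X$ has a smooth model that is finite over the $j$-line, so there is only one ordinary vertex.

Suppose that $p^n\|N$ with $n\ge1$, and consider $X(N)$ first. Its ordinary vertices correspond to the irreducible components of its reduction. By \cite[Theorem 13.7.6 and Corollary 12.6.2]{KM}, they are in $\SL_2(\BZ/N\BZ)$-equivariant bijection with the cyclic subgroups $\ell\subset(\BZ/N\BZ)^2$ of order $p^n$. At the vertex $o_\ell$, the group $\ell$ consists of the $N$-torsion points that reduce to the origin.

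Fix $U\in(\BZ/N\BZ)^2$ of order $p$, and define a modular unit by
\[
u=\frac{y(U)^4}{\Delta}\quad(p\ne2),\qquad u=\frac{\Delta(E,\omega)}{\Delta(E/\langle U\rangle,\omega_{\langle U\rangle})}\quad(p=2).
\]
On an ordinary curve, a point of order $p$ in the formal group has a parameter of absolute value $p^{-1/(p-1)}$. Hence $\log|u|(o_\ell)$ equals $b:=12\log p/(p-1)$ if $U\in\ell$, and $0$ otherwise.

So $\log|u|$ is not constant on the connected set $\{|j|\le1\}$, and it has non-zero slope on some segment of this set. Extend that segment by Lemma \ref{lem:paths}(a). The zeros and poles of $u$ are cusps, so the extended path meets an ordinary vertex on each side. We obtain subgroups $\ell\ni U$ and $\ell'\not\ni U$, and a path from $o_\ell$ to $o_{\ell'}$ along which $\log|u|$ strictly decreases. The stabilizer of $U$ fixes $u$, and acts transitively on the pairs $(\ell,\ell')$ with $U\in\ell$ and $U\notin\ell'$. Such a path therefore exists for each of these pairs, and its length is at most $b$. Varying $U$, we see that $\res(o_\ell,o_{\ell'})\le b$ whenever $\ell\cap\ell'=0$. For any two subgroups $\ell,\ell'$ there is a third one that meets both trivially, so $\res(o_\ell,o_{\ell'})\le2b$ in general.

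For $X_1(N)$, use the map $X(N)\to X_1(N)$ that forgets $T_2$, and take $U=(N/p)T_1$. Then $u$ is a function on $X_1(N)$. It is still strictly monotone along the images of our paths, so these images have length at most $b$. The subgroups $\ell'\not\ni U$ form a single orbit under the stabilizer of $T_1$, so they give a single vertex of $X_1(N)^{\an}$. Every ordinary vertex is within distance $b$ of that one. As $b=O(\varepsilon_v)$, we are done.
\end{proof}

Suppose that $E$ has good reduction at a finite place $v\mid p$. For a rational differential $\eta$ on $E$, let $\|\eta\|$ be the absolute value of $\eta/\omega$ at the generic point of the special fibre, where $\omega$ is a N\'eron differential. The invariant derivation is integral, so
\begin{equation}\label{eq:dlog}
\|df/f\|\le1
\end{equation}
for every non-zero rational function $f$ on $E$. The next lemma is an elementary form of known estimates for the Hodge--Tate map, compare \cite{Col} and \cite{Far}.

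\begin{lemma}\label{lem:eta}
In this situation, every point $T$ of order $N$ satisfies
\[
\delta_v(T)-\frac{\log p}{p-1}\le\log^+\|\eta_T\|\le\delta_v(T).
\]
\end{lemma}

\begin{proof}
Since $\varphi_T(T)=O$, the divisor $\hat\varphi_T^*((T)-(O))$ is the divisor of a function $g$ on $E'=E/\langle T\rangle$. We scale $g$ so that $g^N=f_T\circ\hat\varphi_T$. Then $dg/g=\hat\varphi_T^*\eta_T$ has norm $e^{-\delta_v(T)}\|\eta_T\|$, and (\ref{eq:dlog}) on $E'$ gives the upper bound.

The class of $(T)-(O)$ has order exactly $N$. So over $E\setminus\{O,T\}$, the map $\hat\varphi_T$ is the Kummer covering $g^N=f_T$. Choose a residue disc of $E$ that contains neither $O$ nor $T$, with coordinate $t$. On this disc $\eta_T=\phi(t)\,dt$, where the coefficients of the power series $\phi$ are bounded by $\|\eta_T\|$. The $k$-th coefficient of $\exp\int_0^t\phi$ is then at most $\max(1,\|\eta_T\|)^k/|k!|$. Hence this series converges for
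\[
|t|<r:=p^{-1/(p-1)}\max(1,\|\eta_T\|)^{-1}.
\]
Up to a constant factor it is an $N$-th root of $f_T$, so it defines a section of $\hat\varphi_T$ over $\{|t|<r\}$. By connectedness, the section takes its values in a single residue disc of $E'$. Its derivative at $0$ has absolute value $e^{\delta_v(T)}$. The Schwarz lemma gives $re^{\delta_v(T)}\le1$, which is the lower bound.
\end{proof}

We come to the central estimate.

\begin{lemma}\label{lem:finite}
Let $v$ be finite. For every $P\in X(K)$ and every ordinary vertex $o$,
\[
R_v(P,o)=-H_v(P)+\kappa_v(P)+O(\varepsilon_v).
\]
\end{lemma}

\begin{proof}
By Lemma \ref{lem:diam} and (\ref{eq:triangle}), it is enough to prove the upper bound for one vertex and the lower bound for one vertex. If $P$ is a cusp, apply Lemma \ref{lem:paths}(c) to its cuspidal disc. Otherwise, both sides change in the same way when $\omega$ is rescaled, so we may assume that $\|\omega\|_v=1$. Then $H_v(P)=\delta_v(P)$.

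Suppose that $P$ lies in the cuspidal disc of a cusp $c$ of width $w$. Then $\xi_P$ is a unit times $w\,ds_c/s_c$, and $\delta_v(P)=-\log|w|$. At the boundary point $o$ of the disc, Lemma \ref{lem:paths}(c) gives $R_v(P,o)=\log|w|+\kappa_v(P)$, as required.

From now on $E$ has good reduction, so $\kappa_v(P)=0$. If $v\nmid N$, then $\delta_v(P)=0$, and the Kodaira--Spencer map is an isomorphism on the smooth model of $Y$ \cite[Section 10.13]{KM}. Lemma \ref{lem:paths}(c), applied to the residue disc of $P$, gives $R_v(P,o)=0$.

It remains to treat a place above a prime $p\mid N$. Write $\alpha\lesssim\beta$ if $\alpha\le e^{O(\varepsilon_v)}\beta$, and $\alpha\approx\beta$ if $\alpha\lesssim\beta\lesssim\alpha$. Thus $p^{1/(p-1)}\approx|2|\approx|3|\approx1$. Let $M$ be the maximum of $1$ and of the numbers $|A(T)|$, where $T$ runs over the one or two marked points of $P$. We will show that
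\[
\log M=\delta_v(P)+O(\varepsilon_v)\quad\text{and}\quad R_v(P,o)=-\log M+O(\varepsilon_v).
\]

\smallskip
\emph{Step 1: the size of $M$.}
The second division polynomial is $y$, and the third is
\[
\Psi=3x^4-\tfrac32g_2x^2-3g_3x-\tfrac1{16}g_2^2.
\]
For a torsion point $U\ne O$, let $\rho(U)$ be the absolute value of its formal parameter if $U$ reduces to the origin, and let $\rho(U)=1$ otherwise. Then $p^{-1/(p-1)}\le\rho(U)\le1$. On the smooth model, the $k$-th division polynomial has divisor $[k]^*(O)-k^2(O)$. Its absolute value at $T$ is therefore $\rho(kT)\rho(T)^{-k^2}$ for $k=2,3$. Hence
\begin{equation}\label{eq:sizes}
|x|,\ |g_2|,\ |g_3|\lesssim1,\qquad|y|\approx|\Psi|\approx1,\qquad|\Delta|=1.
\end{equation}
At the generic point of the special fibre we have $|\mathbf x-x|\ge1$ and $|\mathbf y|\le1$. So (\ref{eq:eta}) and Lemma \ref{lem:eta} give
\[
\max(1,|A(T)|)\approx\max(1,\|\eta_T\|)\approx e^{\delta_v(T)}.
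\]
This proves that $M\approx e^{\delta_v(P)}$ on $X_1(N)$. On $X(N)$, let $T=k_1T_1+k_2T_2$ be any point of order $N$. Then $\eta_T-k_1\eta_{T_1}-k_2\eta_{T_2}$ is of the form $df/f$, so $\|\eta_T\|\le\max(1,\|\eta_{T_1}\|,\|\eta_{T_2}\|)$ by (\ref{eq:dlog}). Thus $M\approx\max_Te^{\delta_v(T)}$, and Lemma \ref{lem:hecke} gives $M\approx e^{\delta_v(P)}$ again.

\smallskip
\emph{Step 2: a bounded function with a large derivative.}
Choose the marked point for which $|A|$ is largest. The form $F=y^3/\Psi$ has weight one and vanishes nowhere on $S$. So
\[
\tilde x=x/F^2,\qquad\tilde y=y/F^3,\qquad\tilde g_2=g_2/F^4,\qquad\tilde g_3=g_3/F^6
\]
are regular functions on $Y$. By (\ref{eq:sizes}), they are $\lesssim1$ at all classical points of $\{|j|\le1\}$, and hence on all of this set. Let $f$ be one of the four for which $D:=|\partial f(P,\omega)|$ is largest. We claim that $D\gtrsim M$.

By Lemma \ref{lem:ode},
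\[
2\tilde g_2\,\partial\tilde g_3-3\tilde g_3\,\partial\tilde g_2=F^{-10}(2g_2\,\partial g_3-3g_3\,\partial g_2)=\tfrac23F^{-10}\Delta,
\]
so $D\gtrsim1$. Next, $\Psi^3/\Delta^2$ has weight zero. It is therefore a quotient of two fixed polynomials in $\tilde x,\tilde g_2,\tilde g_3$ over $\BZ[\frac12]$, and the denominator $(\Delta/F^{12})^2$ has absolute value $\approx1$. The chain rule gives $|\partial(\Psi^3/\Delta^2)|\lesssim D$, that is, $|\partial\Psi|\lesssim D$. On the other hand, the partial derivative of $\Psi$ with respect to $x$ is $3y^2$, so Lemma \ref{lem:ode} shows that
\[
\partial\Psi-3Ay^3\in\BZ[\tfrac16][x,g_2,g_3]
\]
is a fixed polynomial. Hence $|A|\lesssim\max(D,1)\lesssim D$, which proves the claim.

Now (\ref{eq:KS}) and Lemma \ref{lem:paths}(b) provide an ordinary vertex $o$ with
\[
R_v(P,o)\le-\log M+O(\varepsilon_v).
\]

\smallskip
\emph{Step 3: a disc around $P$.}
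Let $B\approx1$ be an upper bound for $1$, $|g_2|$, $|g_3|$ and the coordinates of the marked points. Consider the polynomial ring in the variables $g_2$, $g_3$ and, for each marked point, $x,y,A$. Give it the Gauss norm in which each $A$ has norm $M$ and the other variables have norm $B$. The formulas of Lemma \ref{lem:ode} have degree at most one in $A$. So they define a derivation of this ring whose operator norm is $\lesssim M$. Since $|k!|\ge p^{-k/(p-1)}$, there is a radius $r_0\approx1/M$ such that the series
\[
\sum_{k\ge0}\frac{t^k}{k!}\,\partial^kG(P,\omega),\qquad G=g_2,\ g_3,\ x,\ y,
\]
converge and are bounded by $B$ on $\{|t|<r_0\}$. As $\partial$ is a derivation of the coordinate ring of $S$ and $\partial\Delta=0$, these series define an analytic map from the disc to $S^{\an}$. Let $\iota$ be its projection to $Y^{\an}$. Then $\iota(0)=P$, and $\iota^*\xi_P=dt$ by (\ref{eq:KS}).

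The forms $y$ and $\Psi$ have no zeros on $S$, so their absolute values are constant on the disc. Hence $f\circ\iota$ and $j\circ\iota$ are $\lesssim1$ there. By Step 2 we also have $r_0|(f\circ\iota)'(0)|\gtrsim1$. It follows that on a smaller disc, of radius $r_1\approx r_0$, the map $f\circ\iota$ is an isomorphism onto a disc and $|j\circ\iota-j(P)|<1$. By the first property, $\iota$ is an open immersion on $\{|t|<r_1\}$. By the second, its image contains no ordinary vertex. Lemma \ref{lem:paths}(c) now gives
\[
R_v(P,o)\ge\log r_1=-\log M+O(\varepsilon_v).\qedhere
\]
\end{proof}

We can now state the comparison in a form that holds at all places.

\begin{lemma}\label{lem:local}
Let $v$ be any place. For distinct $P,Q\in X(K)$ we have
\begin{equation}\label{eq:upper}
R_v(P,Q)\le-H_v(P)-H_v(Q)+\kappa_v(P)+\kappa_v(Q)+O(\varepsilon_v),
\end{equation}
and for $P\in Y(K)$ we have
\begin{equation}\label{eq:lower}
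R_v(P,\infty)\ge-H_v(P)-2\kappa_v(P)-O(\varepsilon_v).
\end{equation}
\end{lemma}

\begin{proof}
Let $v$ be finite. Then (\ref{eq:upper}) follows from (\ref{eq:triangle}) and Lemma \ref{lem:finite}. Let $o$ be the boundary point of the cuspidal disc of $\infty$, so that $R_v(\infty,o)=0$. This disc is a tree attached to the rest of the curve at $o$. So $R_v(P,\infty)$ equals $R_v(P,o)$ if $P$ is outside the disc, and $R_v(P,o)-2\kappa_v(P)$ if $P$ is inside. In both cases Lemma \ref{lem:finite} gives (\ref{eq:lower}).

Let $v$ be infinite, and give $Y(\BC)$ its hyperbolic metric. For each $P\in X(\BC)$ we choose a chart $t_P$ that maps a neighbourhood $V_P$ of $P$ onto the unit disc, with $t_P(P)=0$. If $|s_c(P)|<e^{-4\pi}$ for a cusp $c$, we take
\[
t_P=e^{3\pi}\big(s_c-s_c(P)\big).
\]
Otherwise the injectivity radius at $P$ exceeds $1/5$. Indeed, the group of $Y$ has no elliptic elements, its hyperbolic elements have trace at least $3$ in absolute value, and its parabolic elements move a lift of $P$ by at least $2\,\mathrm{arcsinh}(1/4)$. In this case we let $V_P$ be the hyperbolic disc of radius $1/5$.

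Let $X'$ be the complement of the discs $\{|s_c|<e^{-6\pi}\}$. In both cases the annulus $\{\frac12\le|t_P|<1\}$ lies in $X'$. On $V_P\cap X'$ the hyperbolic metric is comparable with $|dt_P|$, with absolute constants.

Fix a smooth function $\gamma\ge0$ on $\BC^\times$ that equals $-\log|t|$ for $|t|\le\frac12$ and vanishes for $|t|\ge\frac34$. Let $\gamma_P=\gamma\circ t_P$, extended by zero. Let $\mathcal L$ be $-\frac1{2\pi}$ times the Laplacian, regarded as a conformally invariant operator from functions to measures. Then $\mathcal L\gamma_P$ is the Dirac mass at $P$ minus a smooth signed measure $\nu_P$ of mass $1$. The hyperbolic density of $\nu_P$ is bounded, and it is supported on a subset of $X'$ of bounded area.

Put $\nu=\nu_P-\nu_Q$, and let $u$ be a smooth solution of $\mathcal Lu=\nu$ on $X(\BC)$ with hyperbolic mean zero. Then $g_{P-Q,v}=\gamma_P-\gamma_Q+u$. Green's formula gives $u(P)=\int u\,\nu_P+\int\gamma_P\,\nu$, and likewise at $Q$. Therefore
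\begin{equation}\label{eq:arch}
R_v(P,Q)=\log\Big|\frac{\xi_P}{dt_P}\Big|+\log\Big|\frac{\xi_Q}{dt_Q}\Big|-\gamma_P(Q)-\gamma_Q(P)+\int(\gamma_P-\gamma_Q)\,\nu+\int u\,\nu.
\end{equation}
The first integral is $O(1)$, because $\gamma$ is integrable and $\nu$ has bounded density in every chart $t_P$, $t_Q$. For the second we use Selberg's theorem \cite{Sel}: the spectrum of the Laplacian on $Y(\BC)$ lies in $\{0\}\cup[\frac3{16},\infty)$. It gives
\[
\frac1{2\pi}\|\nabla u\|_2^2=\int u\,\nu\ll\|u\|_2\ll\|\nabla u\|_2,
\]
so this integral is $O(1)$ too.

The hyperbolic norm of $dq/q$ is $2\pi\,\mathrm{Im}\,\tau$. So for $P\in Y$, the hyperbolic norm of $\xi_P$ is a fixed multiple of $\|\omega\|_v^2$. Near a cusp, the hyperbolic norm of $ds_c$ is $-|s_c|\log|s_c|$. For every $P\in X$ we obtain
\[
\log\Big|\frac{\xi_P}{dt_P}\Big|=-H_v(P)+\kappa_v(P)-\log^+\kappa_v(P)+O(1).
\]
Since $\gamma\ge0$, inequality (\ref{eq:upper}) now follows from (\ref{eq:arch}). Our choice of charts also shows that $\gamma_P(\infty)+\gamma_\infty(P)\le2\kappa_v(P)+O(1)$ for $P\in Y$. As $\kappa_v(P)\ge\log^+\kappa_v(P)$, this gives (\ref{eq:lower}).
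\end{proof}

We multiply (\ref{eq:upper}) and (\ref{eq:lower}) by $-n_v$ and sum over all places. Using (\ref{eq:decomp}), (\ref{eq:Hsum}), (\ref{eq:kappa}) and (\ref{eq:eps}), we find
\begin{align*}
\hh(P-Q)&\ge H(P)+H(Q)-O\Big(\frac{H(P)+H(Q)}{\sqrt N}+\log\log N\Big),\\
\hh(P-\infty)&\le H(P)+O\Big(\frac{H(P)}{\sqrt N}+\log\log N\Big).
\end{align*}
The first inequality is (\ref{eq:main2}). Its case $Q=\infty$, together with the second, gives (\ref{eq:main1}) for non-cuspidal $P$. At a cusp, the left side of (\ref{eq:main1}) is zero. Theorem \ref{Main} is proved.
\qed

\begin{proof}[Proof of Corollary \ref{cor}]
A non-cuspidal point satisfies $H(P)\ge\frac12\log N$ on $X_1(N)$, and $H(P)\ge\log N$ on $X(N)$. So the lower bounds follow from (\ref{eq:main1}) when $N\ge C^2$, and they are trivial for smaller $N$.

There are infinitely many points of $X(N)$ whose $j$-invariant is a root of unity. By (\ref{eq:jF}) they have $H(P)=\log N+O(1)$. This bounds the essential minimum from above, and hence also $m(X(N))$.

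If all prime factors of $N$ are $1$ modulo $4$, there is an $\alpha\in\BZ[i]$ such that $\BZ[i]/\alpha\BZ[i]$ is cyclic of order $N$. Let $E$ be the curve with $j(E)=1728$, and let $T$ generate the kernel of $\alpha$ on $E$. Then $E/\langle T\rangle\cong E$, so $H(E,T)=\frac12\log N+O(1)$.
\end{proof}

\begin{rem}
Theorem \ref{Main} makes no claim about $X_0(N)$, where two steps of the proof fail. The group $\Gamma_0(N)$ may have elliptic elements, and these contribute to $R_v$. Moreover, when $p$ divides $N$ exactly once, a point can lie in the middle of a supersingular annulus of length at least $\log p$. Its resistance to the ordinary vertices then contains a further term of size $\log p$, so the main term has to be modified.
\end{rem}

\end{document}
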